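\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Board}{\mathbb{B}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\aeq}{=_{\mathrm{a.e.}}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The periodic tiling conjecture in the plane]{A counterexample to the periodic tiling conjecture in the plane}
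\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05B45, 52C20, 52C22, 52C23}

\begin{abstract}
The continuous periodic tiling conjecture predicts that a bounded measurable set which tiles $\R^d$ by translations can also do so periodically. It is true for $d=1$. Greenfeld and Tao disproved it for large $d$, and a recent preprint of OpenAI does so for $d=3$. We disprove it in the plane, by a finite union of axis-parallel rectangles. For every $d\geq3$ we also construct a finite union of boxes that tiles $\R^d$ by translations, and none of whose tilings has even one non-zero period. In both results the dimension is the least possible for unions of boxes. Our tiles can be laid along either of two incommensurable lattices. An obstruction modulo $2$ prevents the first lattice from being used alone, and an obstruction modulo $3$ does the same for the second.
\end{abstract}

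\maketitle

\section{Introduction}

It has been known since the work of Berger \cite{Ber} that a finite collection of shapes may tile the plane by translations without being able to do so periodically. A single shape was long expected to behave better. Greenfeld and Tao \cite{GT} showed that this expectation is wrong in high dimensions. In the plane, however, the known results on translates of one shape have all been positive. In this paper we construct a planar shape whose translates tile the plane, but never periodically.

\subsection{The periodic tiling conjecture}

For subsets $X,T,Y$ of an abelian group, $X\oplus T=Y$ means that the sets $x+T$, $x\in X$, partition $Y$. If $\Sigma\subset\R^d$ is bounded and has positive measure, the \emph{tiling equation}
\[
\Lambda\oplus\Sigma\aeq\R^d
\]
asks for a countable set $\Lambda$ such that almost every point lies in $\lambda+\Sigma$ for exactly one $\lambda\in\Lambda$. Its solutions are the \emph{tiling sets} of $\Sigma$. A \emph{period} of $\Lambda$ is a vector $w$ with $\Lambda+w=\Lambda$, and $\Lambda$ is \emph{periodic} if its periods span $\R^d$. A solvable tiling equation is \emph{aperiodic} if no solution is periodic, and \emph{strongly aperiodic} if no solution has a non-zero period.

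\begin{conjecture}[Continuous periodic tiling conjecture \cite{GS,LW}]\label{ptc}
No tiling equation $\Lambda\oplus\Sigma\aeq\R^d$ is aperiodic.
\end{conjecture}

The discrete version of the conjecture concerns finite subsets of a finitely generated abelian group. The state of knowledge on the two versions is as follows.

\begin{itemize}
\item Conjecture \ref{ptc} holds in $\R$ \cite{LW}. The discrete version holds in $\Z\times G_0$ for finite abelian $G_0$ \cite{GT2}, and in $\Z^2$ \cite{BH}.
\item Greenfeld and Tao \cite{GT} disproved the discrete version in a group $\Z^2\times G_0$ with $G_0$ finite. They deduced counterexamples in $\Z^d$ and $\R^d$ for very large $d$.
\item A preprint of OpenAI \cite{OAI} gives counterexamples in $\Z^3$ and $\R^3$. It makes no claim of strong aperiodicity. Building on it, Demaine and Langerman \cite{DL} proved that tiling by translates of one connected polycube is undecidable in dimension three.
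\item In $\R^2$, Conjecture \ref{ptc} holds for topological disks \cite{GBN,Ken} and for polygonal sets with rational vertices \cite{DGGM1}.
\item De Dios Pont, Greb\'ik, Greenfeld and Madrid \cite{DGGM2} proved that if a finite union of axis-parallel rectangles tiles $\R^2$, then it has a tiling set which is a finite union of translated lattices and has a non-zero period. They also showed that it tiles periodically if some tiling set $\Lambda$ has \emph{finite local complexity}, that is, if $\Lambda-\Lambda$ is locally finite.
\end{itemize}

The planar case of Conjecture \ref{ptc} is posed in \cite[Question 10.2]{GT}. It is left open in \cite{DGGM2}, even for unions of rectangles.

\subsection{Results}

Our main result settles this case.

\begin{theorem}[Counterexample in the plane]\label{main}
Let $\theta$ be any irrational number. There is a finite union $\Sigma\subset\R^2$ of axis-parallel rectangles, with vertices in $\Z\times(\Z+\theta\Z)$, for which $\Lambda\oplus\Sigma\aeq\R^2$ is aperiodic. Moreover, every period of every tiling set is vertical, and no tiling set has finite local complexity.
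\end{theorem}

With one more dimension, the last period can be removed.

\begin{theorem}[Strongly aperiodic counterexample]\label{main-strong}
For every $d\geq3$ there is a finite union $\Sigma\subset\R^d$ of axis-parallel boxes for which $\Lambda\oplus\Sigma\aeq\R^d$ is strongly aperiodic.
\end{theorem}

Together with \cite{LW}, these theorems answer the Euclidean part of \cite[Question 10.1]{GT}.

\begin{corollary}[The exact range of the conjecture]
Conjecture \ref{ptc} holds in $\R^d$ if and only if $d=1$.
\end{corollary}

They also show that the group $\Z^2\times G_0$ in \cite[Theorem 1.4]{GT} can lose a copy of $\Z$ if the finite factor is replaced by a circle.

\begin{corollary}[Counterexample in rank one]\label{cylinder}
Some finite union of arcs tiles $\Z\times\R/\Z$ by translations, but has no tiling set invariant under a discrete cocompact subgroup.
\end{corollary}

\begin{remark}[Sharpness]
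By \cite{DGGM1}, the irrational number in Theorem \ref{main} cannot be dispensed with. By \cite{DGGM2}, Theorem \ref{main-strong} is false for $d=2$. Conversely, Theorem \ref{main} shows that the tilings provided by \cite{DGGM2} cannot in general be made periodic. Our tiles are disconnected, and we obtain nothing new for finite tiles in $\Z^d$.
\end{remark}

\subsection{Previous works and constructions}

The tiles in \cite{GT,OAI,DL} encode an infinite Sudoku puzzle whose solutions are non-periodic for $p$-adic reasons. The mechanism here is different. Each of our tiling sets is the union of just two periodic sets, whose lattices are incommensurable.

A planar tiling whose periodic pieces have incommensurable lattices appears in \cite[Section 3.2]{Bolzano}, and \cite{DGGM2} points to this phenomenon as the obstacle to proving Conjecture \ref{ptc} for unions of rectangles. Our contribution is to force it in \emph{every} tiling. We adapt three existing ideas.

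\begin{itemize}
\item Constraining tilings by bumps and dents goes back to Golomb \cite{Gol}; see also \cite[Section 2]{GT}.
\item A set with prescribed images modulo two lattices can be made by cutting and pasting along their sum. This is how common fundamental domains are constructed; see Grepstad and Kolountzakis \cite{GK}. We need only an elementary case.
\item Several tiles can be stacked as layers of one tile, as in \cite[Section 3]{GT}. Pairwise coprime moduli keep the auxiliary groups cyclic, as in \cite{OAI}.
\end{itemize}

For tilings by congruent copies rather than translates, a strongly aperiodic tile in $\R^3$ was recently announced by Tsiokos \cite{Tsi}. The proofs of Theorems \ref{main} and \ref{main-strong} do not rely on any of the works cited above.

\subsection{Our argument and the organization of the paper}

In Section \ref{sec:force} we show that certain linear constraints on a tiling set can be absorbed into the tile. In Section \ref{sec:two} we use this to reduce both theorems to a finite problem. We need two periodic subsets of $\Z^2$ which tile complementary unions of columns, although neither tiles $\Z^2$. We shear one of them irrationally, which does not change the columns that it covers. We then build a single tile which can imitate either set, and can do nothing else.

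The finite problem is solved by means of a puzzle on a four-dimensional board. The puzzle asks for a splitting of the board into two parts, one subject to a rule modulo $2$ and the other to a rule modulo $3$. In Section \ref{sec:encode} we encode each rule in a finite tile, and in Section \ref{sec:balance} we adjust these tiles so that they can be merged. In Section \ref{sec:solve} we solve the puzzle.

\subsection{Notation}

A \emph{box} is a product of bounded intervals $[a,b)$, and a \emph{polybox} is a non-empty finite union of boxes. We write $Q=[0,1)^d$, $e_1,\dots,e_d$ for the standard basis, and $B(z,r)$ for an open ball. The symbol $\uplus$ denotes disjoint union. We abbreviate $\Z/n\Z$ to $\Z_n$, and identify a residue with its least non-negative representative when comparing it with an integer.

If $a$ is a countably supported function on $\R^d$, then $a*f=f*a$ is the function $x\mapsto\sum_z a(z)f(x-z)$, and $\supp a=\{z:a(z)\neq0\}$. We write $\delta_z=1_{\{z\}}$. Thus the tiling equation reads $1_\Sigma*1_\Lambda\aeq1$. The index $c$ always ranges over $\{0,1\}$.

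\section{Building a single tiling equation from a constrained tiling equation}\label{sec:force}

The following theorem allows us to add linear equations to a tiling equation without raising the dimension.

\begin{theorem}[Absorbing linear constraints]\label{force}
Let $d\geq2$ and let $\Sigma_0\subset\R^d$ be a polybox. Let $\rho_1,\dots,\rho_J\colon\R^d\to\Z$ be finitely supported, with $\rho_j\geq-1$. Suppose that for each $j$ some translate of $\{\rho_j=-1\}$ lies in the interior of $\Sigma_0$, and that the system
\begin{equation}\label{system}
\Lambda\oplus\Sigma_0\aeq\R^d,\qquad \rho_j*1_\Lambda=0\quad(j=1,\dots,J)
\end{equation}
has a solution. Then there is a polybox $\Sigma$ whose tiling sets are exactly the solutions of \eqref{system}. One can take $1_\Sigma=1_{\Sigma_0}+\sum_j\rho_j*1_{E_j}$, where the $E_j$ are polyboxes with rational vertices.
\end{theorem}

We will give each bump $E_j$ more corners than the whole of the tile constructed before it. The next lemma prevents these corners from cancelling among themselves. It is a standard fact about Newton polytopes.

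\begin{lemma}[Extreme points survive convolution]\label{newton}
Let $a,b\colon\R^d\to\Z$ be non-zero and finitely supported. Then $|\supp(a*b)|$ is at least the number of vertices of the convex hull of $\supp a$. In particular, $a*b\neq0$.
\end{lemma}

\begin{proof}
Given a vertex $z$, choose a linear functional which is maximized on $\supp a$ only at $z$. After a perturbation, it is also maximized on $\supp b$ at a single point $z'$. Then $z+z'$ has a unique representation in $\supp a+\supp b$, so it lies in $\supp(a*b)$. By this uniqueness, different vertices give different points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{force}]
If $f$ is an integer combination of finitely many indicators of boxes, its distributional derivative $\partial f\coloneqq\partial_1\cdots\partial_d f$ is an integer combination of point masses at their vertices. We regard $\partial f$ as a finitely supported function. If $\Lambda$ is locally finite and $f*1_\Lambda\aeq1$, then $\partial f*1_\Lambda=0$.

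Choose $w_1,\dots,w_J$ so that the points $w_j+z$, where $1\leq j\leq J$ and $\rho_j(z)=-1$, are interior to $\Sigma_0$. By perturbing the $w_j$ we make these points distinct. Let $w_0$ be one further interior point. Choose $r>0$ so that the balls of radius $r$ about $w_0$ and about all the points $w_j+z$ are disjoint and lie in $\Sigma_0$. Let $R\geq1$ be an integer bounding all the $|\supp\rho_j|$, and put $\varepsilon=r/(4R+4)$.

Starting from $f_0=1_{\Sigma_0}$, define
\[
f_j=f_{j-1}+\rho_j*1_{E_j},\qquad E_j=Z_j+[0,\eta_j)^d.
\]
Here $Z_j\subset B(w_j,\varepsilon/2)$ is a finite set of rational points in convex position, for instance on a parabola, with
\begin{equation}\label{many}
|Z_j|>|\supp\partial f_{j-1}|.
\end{equation}
The rational number $\eta_j>0$ is so small that the cubes forming $E_j$ are disjoint and have closures in $B(w_j,\varepsilon)$. The sets that have been subtracted are disjoint subsets of $\Sigma_0\setminus B(w_0,r)$. Hence $f_j\geq1_{B(w_0,r)}$ for all $j$.

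We claim that
\begin{equation}\label{peel}
f_j*1_\Lambda\aeq1\quad\Longrightarrow\quad\rho_j*1_\Lambda=0.
\end{equation}
Assume the left side. The balls $B(w_0+\lambda,r)$, $\lambda\in\Lambda$, are then disjoint, so any open ball of radius $r$ contains at most one point of $\Lambda$. It follows that such a ball contains at most $|\supp a|$ points of $\supp(a*1_\Lambda)$, for any finitely supported $a$.

Suppose that $\mu=\rho_j*1_\Lambda$ is non-zero at a point $z$. The ball $B(z,r)$ contains at most $R-1$ other points of $\supp\mu$. So for some $1\leq k\leq R$, the function $\mu$ vanishes on the shell $4k\varepsilon\leq|x-z|<4(k+1)\varepsilon$. Let $\mu'\neq0$ be the restriction of $\mu$ to $B(z,4k\varepsilon)$. The function
\[
\partial1_{E_j}*\mu'=1_{Z_j}*\bigl(\partial1_{[0,\eta_j)^d}*\mu'\bigr)
\]
is supported in $B(z+w_j,(4k+1)\varepsilon)$, and it agrees with $\partial1_{E_j}*\mu$ on that ball. By two applications of Lemma \ref{newton}, it is non-zero at $|Z_j|$ or more points. On the other hand,
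\[
\partial1_{E_j}*\mu=-\partial f_{j-1}*1_\Lambda
\]
is non-zero at no more than $|\supp\partial f_{j-1}|$ points of that ball. This contradicts \eqref{many}, and proves \eqref{peel}.

By \eqref{peel}, the equation $f_j*1_\Lambda\aeq1$ is equivalent to the two equations $f_{j-1}*1_\Lambda\aeq1$ and $\rho_j*1_\Lambda=0$. So $f_J*1_\Lambda\aeq1$ is equivalent to \eqref{system}. Since there is a solution, the non-negative integer-valued function $f_J$ is at most $1$. It is therefore the indicator of a polybox $\Sigma$.
\end{proof}

\section{Building an aperiodic tiling equation from a complementary pair}\label{sec:two}

We now isolate the finite problem behind the construction.

\begin{definition}[Complementary pair]\label{pair}
Let $N_0,N_1,V_0,V_1$ be positive integers such that $\gcd(V_0,V_1)=1$ and $g\coloneqq\gcd(N_0,N_1)$ is less than both $N_0$ and $N_1$. Put $G_c=\Z_{N_c}\times\Z_{V_c}$, and let $\pr_c\colon G_c\to\Z_g$ reduce the first coordinate modulo $g$. Two sets $T_0\subset G_0$ and $T_1\subset G_1$ form a \emph{complementary pair} if the following hold.
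\begin{itemize}
\item[(i)] (Equal projections) $|T_0\cap\pr_0^{-1}(k)|=|T_1\cap\pr_1^{-1}(k)|$ for all $k\in\Z_g$.
\item[(ii)] (Joint tiling) There are a partition $\Z_g=B_0\uplus B_1$ and sets $X_c\subset G_c$ with $X_c\oplus T_c=\pr_c^{-1}(B_c)$.
\item[(iii)] (No separate tiling) For each $c$, the equation $X\oplus T_c=G_c$ has no solution.
\item[(iv)] (Non-degeneracy) Each $T_c$ contains $(0,0)$ and $(g,0)$.
\end{itemize}
\end{definition}

\begin{theorem}[Existence of a complementary pair]\label{pair-exists}
A complementary pair exists.
\end{theorem}

In this section we deduce the results of the introduction from Theorem \ref{pair-exists}. Write $\Pi=\{0\}\times\R^{d-1}$.

\begin{theorem}[Forcing two lattices]\label{two}
Suppose we are given a complementary pair and $d\geq2$. Let $A_0,A_1$ be invertible linear maps of $\R^d$, and put
\[
\Gamma_c=A_c(N_c\Z\times V_c\Z\times\Z^{d-2}).
\]
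Assume that
\begin{itemize}
\item[(a)] each $A_c$ preserves the first coordinate, and $A_c\Z^d\oplus Q=\R^d$;
\item[(b)] $(\Gamma_0\cap\Pi)+(\Gamma_1\cap\Pi)$ contains $\Z^d\cap\Pi$;
\item[(c)] $\Gamma_0+\Gamma_1$ is dense in $g\Z\times\R^{d-1}$.
\end{itemize}
Then there is a polybox $\Sigma$ which tiles $\R^d$, such that every tiling set has the form $\Lambda=\Lambda_0\uplus\Lambda_1$, where $\Lambda_c$ is a non-empty finite union of cosets of $\Gamma_c$. Every period of $\Lambda$ has a positive integer multiple in $\Gamma_0\cap\Gamma_1$. The $i$-th coordinates of the vertices of $\Sigma$ lie in the $\Q$-span of $1$ and the entries in the $i$-th rows of $A_0$ and $A_1$.
\end{theorem}

\begin{proof}
View $G_c$ as the quotient of $\Z^d$ by $N_c\Z\times V_c\Z\times\Z^{d-2}$. Let $\tilde T_c,\tilde X_c\subset\Z^d$ be the preimages of $T_c,X_c$.

\smallskip
\emph{Step 1: a common tile.} We construct a polybox $\Sigma_0$ with
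\begin{equation}\label{common}
\Gamma_c\oplus\Sigma_0=A_c\tilde T_c+Q\qquad(c=0,1).
\end{equation}
By (i) and (iv) of Definition \ref{pair}, we can match the points of $T_0$ with those of $T_1$ so that matched points have the same image in $\Z_g$, with $(0,0)$ matched to $(0,0)$ and $(g,0)$ to $(g,0)$. By the Chinese remainder theorem, each matched pair has lifts $t_0\in\tilde T_0$ and $t_1\in\tilde T_1$ with the same first coordinate. For the two special pairs, take $t_0=t_1=0$ and $t_0=t_1=ge_1$.

The cubes $C_c=A_ct_c+Q$ differ by a vector of $\Pi$. Hence the boxes
\[
R_k=C_0\cap(C_1-k),\qquad k\in\Z^d\cap\Pi,
\]
of which finitely many are non-empty, partition $C_0$, and the boxes $R_k+k$ partition $C_1$. Use (b) to write $k=\gamma_0-\gamma_1$ with $\gamma_c\in\Gamma_c\cap\Pi$. The box $R_k+\gamma_0$ is congruent to $R_k$ modulo $\Gamma_0$, and to $R_k+k$ modulo $\Gamma_1$. Let $\Sigma_0$ be the union of these boxes over all $k$ and all matched pairs. By (a), the cubes $C_c$ coming from different pairs are disjoint modulo $\Gamma_c$, and \eqref{common} follows.

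Put $\Lambda^*_c=A_c\tilde X_c$. From \eqref{common}, (a) and Definition \ref{pair}(ii) we get
\[
\Lambda^*_c\oplus\Sigma_0=\{x\in\R^d:\lfloor x_1\rfloor\bmod g\in B_c\}.
\]
Thus $\Lambda^*=\Lambda_0^*\uplus\Lambda_1^*$ is a tiling set of $\Sigma_0$, and $\Lambda_c^*$ is $\Gamma_c$-invariant.

\smallskip
\emph{Step 2: the constraints.} Let $O$ be the set of vectors in $g\Z\times\R^{d-1}$ that are differences of two interior points of $\Sigma_0$. It is symmetric, relatively open, and contains $0$. The two special pairs contribute boxes with first sides $[0,1)$ and $[g,g+1)$, so $O$ meets $ge_1+\Pi$. Two distinct points of a tiling set of $\Sigma_0$ never differ by an element of $O$.

For $\pi=(\pi_0,\pi_1)\in\Gamma_0\times\Gamma_1$ put $s(\pi)=\pi_0-\pi_1$. Call $\pi$ \emph{admissible} if $s(\pi)\in O\setminus\{0\}$. We claim that the admissible pairs generate $\Gamma_0\times\Gamma_1$. Let $\Gamma'$ be the group that they generate. Every element of $\ker s$ is a difference of two admissible pairs, so it suffices to show that $s(\Gamma')=\Gamma_0+\Gamma_1$. A dense subgroup of $\Pi$ is generated by its intersection with any neighbourhood of $0$. So by (c), $s(\Gamma')$ contains $(\Gamma_0+\Gamma_1)\cap\Pi$. By (c) again, it contains a vector with first coordinate $g$. This proves the claim.

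Fix a finite symmetric generating set $\Pcal$ of admissible pairs. Choose an admissible $\pi^*$ with $s(\pi^*)$ so small that $\pi+\pi^*$ is admissible for every $\pi\in\Pcal$. For each $\pi$ in
\[
\Pcal^+=\Pcal\cup(\Pcal+\pi^*)\cup\{\pi^*\}
\]
put $\rho_\pi=(\delta_0-\delta_{-\pi_0})*(\delta_0-\delta_{-\pi_1})$. We have $\rho_\pi\geq-1$, and $\rho_\pi$ can be negative only on $\{-\pi_0,-\pi_1\}$. By admissibility, a translate of this set lies in the interior of $\Sigma_0$. Also $\rho_\pi*1_{\Lambda^*}=0$, because each $1_{\Lambda_c^*}$ is annihilated by one of the two factors.

Theorem \ref{force} now provides a polybox $\Sigma$, with vertices as stated, that has $\Lambda^*$ as a tiling set. Every tiling set $\Lambda$ of $\Sigma$ is a tiling set of $\Sigma_0$ and satisfies
\begin{equation}\label{parallelogram}
1_\Lambda(z+\pi_0)+1_\Lambda(z+\pi_1)=1_\Lambda(z)+1_\Lambda(z+\pi_0+\pi_1)
\end{equation}
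for all $z\in\R^d$ and $\pi\in\Pcal^+$. Fix such a $\Lambda$.

\smallskip
\emph{Step 3: splitting $\Lambda$.} Let $\lambda\in\Lambda$ and $\pi\in\Pcal^+$. At least one of $\lambda+\pi_0$ and $\lambda+\pi_1$ lies in $\Lambda$ by \eqref{parallelogram}, and at most one does by admissibility. Let $\tau_\pi(\lambda)$ be the unique $c$ with $\lambda+\pi_c\in\Lambda$.

Suppose that $\pi,\pi',\pi+\pi'\in\Pcal^+$ and $\tau_\pi(\lambda)=c$. Then $\lambda+\pi_c+\pi'_c\in\Lambda$. Indeed, if not, the dichotomy at $\lambda+\pi_c$ for $\pi'$ and the dichotomy at $\lambda$ for $\pi+\pi'$ would give
\[
\lambda+\pi_c+\pi'_{1-c}\in\Lambda,\qquad\lambda+\pi_{1-c}+\pi'_{1-c}\in\Lambda.
\]
This is impossible, as these points differ by $\pm s(\pi)$. Therefore
\[
\tau_{\pi+\pi'}(\lambda)=\tau_{\pi'}(\lambda+\pi_c)=c.
\]
Exchanging $\pi$ and $\pi'$ shows that $\tau_{\pi'}(\lambda)=\tau_{\pi+\pi'}(\lambda)$, and hence $\tau_{\pi'}(\lambda)=\tau_\pi(\lambda)$.

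Apply this with $\pi\in\Pcal$ and $\pi'=\pi^*$. The sets
\[
\Lambda_c=\{\lambda\in\Lambda:\lambda+\pi^*_c\in\Lambda\}
\]
partition $\Lambda$ and satisfy $\Lambda_c+\pi_c\subset\Lambda_c$ for all $\pi\in\Pcal$. Since $\Pcal$ is a symmetric generating set, $\Lambda_c$ is $\Gamma_c$-invariant. Being locally finite, it is a finite union of cosets of $\Gamma_c$.

\smallskip
\emph{Step 4: both parts are non-empty.} Suppose that $\Lambda=\Lambda_c$, and write $\Lambda=Y\oplus\Gamma_c$ with $Y$ finite. By \eqref{common},
\[
\sum_{y\in Y}1_{A_c\tilde T_c+Q}(x-y)=1
\]
for almost every $x$. Choose $x$ so that this holds at every point of $x+A_c\Z^d$. For each $y$, let $k_y\in\Z^d$ be the unique point with $x-y+A_ck_y\in Q$. Evaluating at $x+A_ck$ gives $\sum_y1_{\tilde T_c}(k-k_y)=1$ for all $k\in\Z^d$. So $T_c$ tiles $G_c$, contrary to Definition \ref{pair}(iii).

Finally, a period of $\Lambda$ preserves each $\Lambda_c$, by the definition of these sets. It therefore permutes the finite non-empty set $\Lambda_c/\Gamma_c$, and so has a positive multiple in $\Gamma_c$. A common multiple lies in $\Gamma_0\cap\Gamma_1$.
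\end{proof}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{pair-exists}]
Take $d=2$, let $A_0$ be the identity, and let $A_1(x_1,x_2)=(x_1,x_2+\theta x_1)$. Condition (a) is clear, and (b) holds because $\gcd(V_0,V_1)=1$. The group $\Gamma_0+\Gamma_1$ contains $(0,1)$ and $(0,N_0N_1\theta)$, and its first coordinates form $g\Z$. This gives (c).

Let $\Sigma$ be the tile from Theorem \ref{two}. Since $\Gamma_0\cap\Gamma_1=\{0\}\times V_0V_1\Z$, every period of a tiling set $\Lambda$ is vertical. Since $\Lambda-\Lambda$ contains a coset of $\Gamma_0+\Gamma_1$, it is not locally finite. The vertices of $\Sigma$ lie in $\Q\times(\Q+\theta\Q)$, and dilation by a positive integer clears the denominators.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cylinder}]
The tile just constructed has the form $F+([0,1)\times\{0\})$, where $F\subset\Z\times\R$ is a finite union of segments. The dilate of $\Lambda^*$ lies in $\Z\times\R$ and has a period $(0,h)$ with $h>0$. So $F$ embeds in $\Z\times\R/h\Z$ and tiles this group. A tiling set invariant under a discrete cocompact subgroup would lift to a periodic tiling set of the planar tile. Now rescale the circle.
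\end{proof}

\begin{proof}[Proof of Theorem \ref{main-strong} assuming Theorem \ref{pair-exists}]
Choose real numbers such that $1,\theta_1,\theta_3,\dots,\theta_d$ are linearly independent over $\Q$. Put
\[
A_0x=x+x_2\sum_{j\geq3}\theta_je_j,\qquad A'x=x+\Bigl(\sum_{j\neq2}\theta_jx_j\Bigr)e_2.
\]
Let $A_1$ be the map that first exchanges $x_2$ and $x_3$ and then applies $A'$. Each of $A_0,A'$ is unitriangular for a suitable ordering of the coordinates, and $A_1\Z^d=A'\Z^d$. This gives (a). We have $e_3,\dots,e_d\in\Gamma_0$ and $e_2=A_1e_3\in\Gamma_1$, which gives (b).

It follows that $\Gamma_0+\Gamma_1$ also contains $V_0\sum_{j\geq3}\theta_je_j$ and $V_1\theta_3e_2$. By Kronecker's theorem its closure contains $\Pi$. Its first coordinates form $g\Z$, so (c) holds.

By Theorem \ref{two}, it remains to check that $\Gamma_0\cap\Gamma_1=\{0\}$. Suppose that $A_0x=A'x'$ with $x,x'\in\Z^d$. The third coordinate shows that $\theta_3x_2\in\Z$, so $x_2=0$. The second coordinate then reads $x'_2+\sum_{j\neq2}\theta_jx'_j=0$, so $x'=0$.
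\end{proof}

The next three sections prove Theorem \ref{pair-exists}.

\section{Encoding a puzzle in two finite tiles}\label{sec:encode}

\subsection{The puzzle}

We use the following eleven distinct primes:
\begin{gather*}
p_0=2,\qquad p_1=3,\qquad 23,\\
(n_1,n_2,n_3,n_4)=(5,7,73,13),\qquad(m_1,m_2,m_3,m_4)=(11,17,79,19).
\end{gather*}
Put $I_0=\{1,2\}$ and $I_1=\{3,4\}$. Note that $p_c(p_c-1)\leq n_i<m_i$ for $i\in I_c$. The \emph{board} is the group
\[
\Board=\Z_{n_1}\times\Z_{n_2}\times\Z_{n_3}\times\Z_{n_4},
\]
and its elements are \emph{cells}. An \emph{$i$-line} is a coset of the $i$-th factor.

\begin{definition}[Two-colour puzzle]\label{puzzle}
Suppose that a digit from $\{1,2,3,4\}$ is written in every cell. A cell has \emph{colour} $c$ if its digit lies in $I_c$. An $i$-line is \emph{active} if the digit $i$ occurs on it, and \emph{passive} otherwise. The digits form a \emph{solution} if, for each $c$ and each $i\in I_c$,
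\begin{itemize}
\item[(R1)] all cells of an active $i$-line have colour $c$;
\item[(R2)] on every $i$-line, the number of cells with digit $i$ is divisible by $p_c$.
\end{itemize}
\end{definition}

By (R2), the number of cells of colour $c$ is divisible by $p_c$. Since $|\Board|$ is coprime to $6$, a solution must use both colours. This is the feature that our tiles will inherit.

\begin{proposition}[Solvability]\label{solvable}
The two-colour puzzle has a solution.
\end{proposition}

We postpone the proof to Section \ref{sec:solve}, and fix a solution.

\subsection{The tiles}

Let $M=\prod_{i=1}^4\Z_{m_i}$, and let
\[
K=\Z_{23}\times M\times\Board.
\]
This group is cyclic. We write its elements as $(l,x,y)$, and call $l$ the \emph{layer}. Define $\sigma(l,x)\in\Board$ as follows. If $l\in\{1,2,3,4\}$ and $0\leq x_l<n_l$, then $\sigma(l,x)$ has $l$-th coordinate $x_l\bmod n_l$ and its other coordinates are zero. In all other cases $\sigma(l,x)=0$. The sets
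\[
K_c=\{(l,x,y)\in K: y-\sigma(l,x)\text{ has colour }c\}
\]
partition $K$. Both tiles will lie above the graph of $\sigma$.

For the rest of this section fix $c$, and write $p=p_c$. For $i\in I_c$, let $\bar\imath$ be the other element of $I_c$. Put
\[
Y_i=\Z_{m_i}\times\Z_{n_i},\qquad W_c=\prod_{i\in I_c}Y_i,\qquad\Phi_c=\Z_p\times\Z_p,\qquad\nu_c=\prod_{i\in I_c}n_i.
\]
The group $\Phi_c$ has $p+1$ subgroups of order $p$, which we call \emph{directions}. It is the direct sum of any two different directions. The \emph{vertical} direction is $H_\infty=\{0\}\times\Z_p$.

Attach distinct non-vertical directions $D_i$ to the two digits $i\in I_c$. For each $i\in I_c$, choose a list of directions $H_{i,0},\dots,H_{i,n_i-1}$ in which each of the $p-1$ non-vertical directions other than $D_{\bar\imath}$ occurs exactly $p$ times, and all remaining entries are vertical. In particular,
\begin{equation}\label{transverse}
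D_{\bar\imath}\oplus H_{i,k}=\Phi_c\qquad(0\leq k<n_i).
\end{equation}
Define
\[
C_i(t)=\{t\}\times\Z_{n_i}\subset Y_i\quad(t\in\Z_{m_i}),\qquad
\Delta_i=\biguplus_{k=0}^{n_i-1}\{(k,k)\}\times H_{i,k}\subset Y_i\times\Phi_c.
\]
For $l\in\Z_{23}$ and $x\in M$, define $F_c(l,x)\subset W_c\times\Phi_c$, with the factors arranged in the appropriate order, by
\[
F_c(l,x)=
\begin{cases}
\Delta_i\times C_{\bar\imath}(x_{\bar\imath})&\text{if }l=i\in I_c\text{ and }0\leq x_i<n_i,\\[2pt]
\bigl(\prod_{i\in I_c}C_i(x_i)\bigr)\times H_\infty&\text{otherwise.}
\end{cases}
\]
Our tile is
\[
S_c=\biguplus_{l,x}\{(l,x,\sigma(l,x))\}\times F_c(l,x)\subset K\times W_c\times\Phi_c.
\]

\begin{proposition}[Properties of the tile]\label{tile}\
\begin{itemize}
\item[(i)] There is a set $X'_c$ with $X'_c\oplus S_c=K_c\times W_c\times\Phi_c$.
\item[(ii)] For every character $\chi$ of $\Phi_c$, one has $\sum_{(k,w,\phi)\in S_c}\chi(\phi)>0$.
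\item[(iii)] For $a\in\Z_p$, the number of $(w,\phi)\in F_c(l,x)$ with $\phi_1=a$ equals $p\,u_c(l,x,a)$ for a non-negative integer $u_c(l,x,a)$. Moreover, $\sum_au_c(l,x,a)=\nu_c$ and $u_c(0,0,0)=\nu_c$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of (ii) and (iii)]
Each $F_c(l,x)$ is a disjoint union of $\nu_c$ sets $\{w\}\times H$, where $H$ is a direction. Every direction occurs for some $(l,x)$. The sum of $\chi$ over a direction is $0$ or $p$, and it is $p$ for at least one direction. This gives (ii).

The number of non-vertical sets $\{w\}\times H$ in $F_c(l,x)$ is either $0$ or $p(p-1)n_{\bar\imath}$, and each has exactly one point with $\phi_1=a$. A vertical set has $p$ such points if $a=0$, and none otherwise. For $l=0$ all the sets are vertical. This gives (iii).
\end{proof}

\subsection{Tiling one colour class}

We now prove Proposition \ref{tile}(i). To every cell $y$ of colour $c$ with digit $i$ we assign a coset $J_y$ of $D_i$, as follows. By (R2), the cells with digit $i$ on any $i$-line can be divided into groups of $p$. The members of each group receive the $p$ different cosets of $D_i$. Since $D_i$ is not vertical,
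\begin{equation}\label{vertical}
J_y\oplus H_\infty=\Phi_c.
\end{equation}
A \emph{token} is a pair $(y,\phi)$, where $y$ has colour $c$ and $\phi\in J_y$.

Let $i\in I_c$. The tokens on an active $i$-line can be divided into $n_i$ \emph{batches}, in each of which $\phi$ runs once through a coset of $D_{\bar\imath}$. Indeed, by (R1) every cell of the line has digit $i$ or $\bar\imath$. A cell with digit $\bar\imath$ supplies one batch. On a group of $p$ cells with digit $i$, the value $\phi$ runs once through all of $\Phi_c$, so the group supplies $p$ batches. Label the batches of the line by the elements of $\Z_{n_i}$, and let $\psi_i(y,\phi)$ be the label of the batch containing $(y,\phi)$.

For a token $(y,\phi)$ and $i\in I_c$, define $U_i(y,\phi)\subset\Z_{m_i}\times Y_i$ by
\[
U_i(y,\phi)=
\begin{cases}
\Z_{m_i}\times\{0\}\times\{\psi_i(y,\phi)\}&\text{if the $i$-line through $y$ is active,}\\
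\{0\}\times\Z_{m_i}\times\{0\}&\text{if it is passive.}
\end{cases}
\]
In both cases
\begin{equation}\label{diagonal}
U_i(y,\phi)\oplus P_i=\Z_{m_i}\times Y_i,\qquad\text{where }P_i=\{(t,t,\psi):t\in\Z_{m_i},\ \psi\in\Z_{n_i}\}.
\end{equation}
Let $X'_c$ consist of the points $((0,x,y),w,\phi)$ such that $(y,\phi)$ is a token, $x_j=0$ for $j\notin I_c$, and $(x_i,w_i)\in U_i(y,\phi)$ for both $i\in I_c$. Translation by $X'_c$ preserves the layer, so we may verify the tiling one layer at a time.

\smallskip
\emph{Layers $l\notin I_c$.} Here $\sigma(l,x)$ depends only on the $x_j$ with $j\notin I_c$. The layer of $S_c$ is the product of the graph of this function, the two sets $P_i$, and $H_\infty$. By \eqref{vertical} and \eqref{diagonal}, the translates coming from a cell $y$ of colour $c$ partition
\[
\{(l,x,y+\sigma(l,x)):x\in M\}\times W_c\times\Phi_c.
\]
As $y$ varies, these sets partition layer $l$ of $K_c\times W_c\times\Phi_c$.

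\smallskip
\emph{Layers $l=i\in I_c$.} This layer of $S_c$ has the direct factors $P_{\bar\imath}$ and $\prod_{j\notin I_c}\Z_{m_j}$. By \eqref{diagonal}, for each token the corresponding coordinates are covered exactly once, so we discard them. Only the $i$-th coordinate of a cell is moved in this layer, so we can also work on one $i$-line at a time.

Write $m=m_i$ and $n=n_i$, and identify the line with $\Z_n$. The remaining coordinates $(x_i,y_i,w_i,\phi)$ range over the group
\begin{equation}\label{reduced}
\Z_m\times\Z_n\times\Z_m\times\Z_n\times\Phi_c.
\end{equation}
In these coordinates the layer of $S_c$ is $S'\uplus S''$, where
\begin{align*}
S'&=\{(t,t,k,k,e):0\leq t,k<n,\ e\in H_{i,k}\},\\
S''&=\{(t,0,t,\psi,e):n\leq t<m,\ \psi\in\Z_n,\ e\in H_\infty\}.
\end{align*}
Put $\sigma(t)=t\bmod n$ for $0\leq t<n$, and $\sigma(t)=0$ for $n\leq t<m$. We must show that the translates partition the set of points whose first two coordinates are $(t,y+\sigma(t))$, with $t\in\Z_m$ and $y$ a cell of colour $c$ on the line.

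Suppose first that the line is passive, and let $y$ be one of its cells of colour $c$. This cell has digit $\bar\imath$, so $J_y$ is a coset of $D_{\bar\imath}$. It contributes the translations
\[
(0,y,z,0,\phi),\qquad z\in\Z_m,\ \phi\in J_y.
\]
Add these to the points of $S'\uplus S''$ with a given first coordinate $t$. The sums begin with $(t,y+\sigma(t))$, and their last three coordinates take every value exactly once:
\begin{itemize}
\item If $t<n$, the fourth coordinate determines $k$. The third then determines $z$, and the fifth determines $\phi$ and $e$ by \eqref{transverse}.
\item If $t\geq n$, the third and fourth coordinates determine $z$ and $\psi$. The fifth determines $\phi$ and $e$ by \eqref{vertical}.
\end{itemize}

Suppose now that the line is active. All its cells have colour $c$, so we must cover the whole group \eqref{reduced} exactly once. The translations are
\[
(z,y,0,\psi_i(y,\phi),\phi),\qquad z\in\Z_m,\ (y,\phi)\text{ a token on the line}.
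\]
The third coordinate of a point tells us whether it has to be covered by $S'$ or by $S''$.
\begin{itemize}
\item Suppose that it equals $k<n$, so that we use $S'$. The fourth coordinate determines the batch. By \eqref{transverse}, the fifth determines the token in that batch, together with $e\in H_{i,k}$. The second coordinate then determines $t\in\{0,\dots,n-1\}$, and the first determines $z$.
\item Suppose that it equals $t\geq n$, so that we use $S''$. The second coordinate determines $y$. By \eqref{vertical}, the fifth determines $\phi$ and $e$. The first and fourth coordinates then determine $z$ and $\psi$.
\end{itemize}
At each step there is exactly one choice. This completes the proof of Proposition \ref{tile}. \qed

\section{Building a complementary pair from the two tiles}\label{sec:balance}

The tiles $S_0$ and $S_1$ lie above the same subset of $K$, but with different multiplicities. We correct this by lifting each tile to a larger group. The lift of $S_c$ has degree coprime to $p_c$, so it preserves the obstruction modulo $p_c$.

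\begin{proof}[Proof of Theorem \ref{pair-exists} assuming Proposition \ref{solvable}]
Let $\kappa=|K|$, and identify $K$ with $\Z_\kappa$ by the Chinese remainder theorem. Set
\[
g=6\kappa,\qquad N_c=g\,p_{1-c}\,\nu_{1-c},\qquad V_c=p_c|W_c|.
\]
Our primes are distinct, so $\gcd(N_0,N_1)=g$ and $\gcd(V_0,V_1)=1$. We identify $\Z_g$ with $K\times\Z_2\times\Z_3$, and put $B_c=K_c\times\Z_2\times\Z_3$.

Fix $c$, and write $p=p_c$, $q=p_{1-c}$ and $\nu=\nu_{1-c}$. Group the first coordinate of $\Phi_c$ with $K$, and the second with $W_c$. The Chinese remainder theorem then identifies $K\times W_c\times\Phi_c$ with $G'=\Z_{\kappa p}\times\Z_{V_c}$. It also gives
\[
G_c=G''\times\Z_{q^2},\qquad\text{where }G''=\Z_{\kappa p\nu}\times\Z_{V_c}.
\]
The reduction map $G''\to G'$ is $\nu$-to-one. Let $\hat S_c\subset G''$ be the preimage of $S_c$.

Consider a point of $S_c$ above $(l,x,\sigma(l,x))$. Give its $\nu$ preimages labels in $\Z_q$, using each label $b$ exactly $u_{1-c}(l,x,b)$ times. This is possible by Proposition \ref{tile}(iii). We obtain a function $\beta\colon\hat S_c\to\Z_q$, and we define
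\[
T_c=\{(s,z)\in\hat S_c\times\Z_{q^2}:z\equiv\beta(s)\pmod q\}.
\]
We check the four conditions of Definition \ref{pair}.

(i) The number of points of $T_c$ above $((l,x,\sigma(l,x)),a_0,a_1)\in\Z_g$ is
\[
p\,u_c(l,x,a_c)\cdot u_{1-c}(l,x,a_{1-c})\cdot q=6\,u_0(l,x,a_0)\,u_1(l,x,a_1).
\]
There are none above the other points of $\Z_g$. These counts do not depend on $c$.

(ii) Let $\hat X_c\subset G''$ consist of one preimage of each point of $X'_c$. By Proposition \ref{tile}(i), $\hat X_c\oplus\hat S_c$ is the preimage of $K_c$ in $G''$. Every residue class modulo $q$ in $\Z_{q^2}$ tiles $\Z_{q^2}$ with the translations $0,\dots,q-1$. Hence $X_c=\hat X_c\times\{0,\dots,q-1\}$ satisfies $X_c\oplus T_c=\pr_c^{-1}(B_c)$.

(iii) Suppose that $X\oplus T_c=G_c$. Pull back a non-trivial character $\chi$ of $\Phi_c$ along the surjection $G_c\to G'\to\Phi_c$. Then
\[
\Bigl(\sum_{x\in X}\chi(x)\Bigr)\Bigl(\sum_{t\in T_c}\chi(t)\Bigr)=0.
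\]
The map $T_c\to S_c$ is $q\nu$-to-one, so the second factor is positive by Proposition \ref{tile}(ii). Thus the first factor vanishes for every non-trivial $\chi$. This means that $X$ is equidistributed over $\Phi_c$, so $p^2$ divides $|X|$. Also $p$ divides $|T_c|$, by Proposition \ref{tile}(iii). Hence $p^3$ divides $|G_c|=p^2q^2\kappa\nu|W_c|$, which is false.

(iv) The points $(0,0)$ and $(g,0)$ of $G_c$ both map to the origin of $G'$. The origin belongs to $S_c$, and has $(l,x)=(0,0)$. All its preimages have label $0$, since $u_{1-c}(0,0,0)=\nu$. As $q$ divides $g$, both points lie in $T_c$.
\end{proof}

\section{Solving the puzzle}\label{sec:solve}

We assemble a solution from two-dimensional pieces.

\begin{lemma}[Sharing the crossings]\label{share}
Let $p$ be a prime, and let $n\equiv n'\equiv1\pmod p$. In $\Z_n\times\Z_{n'}$ choose $a>0$ rows $\Z_n\times\{\cdot\}$ and $b>0$ columns $\{\cdot\}\times\Z_{n'}$, where $a\equiv b\equiv2\pmod p$. Then each cell in their union can be given to a chosen line through it, in such a way that every chosen line receives a multiple of $p$ cells.
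\end{lemma}

\begin{proof}
There is a choice only where a chosen row crosses a chosen column. Mark one chosen row and one chosen column. Give a crossing to its row if it lies on exactly one marked line, and to its column otherwise. The marked row receives $n-1$ cells, and each other chosen row receives $n-b+1$. The marked column receives $n'-a+1$ cells, and each other chosen column receives $n'-1$. All four numbers are divisible by $p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{solvable}]
Since $73=34\cdot2+5$, there is a map $h\colon\Z_{73}\to\Z_5\times\Z_7$ all of whose fibres have $2$ or $5$ elements. Give the cell $y$ colour $1$ if
\[
y_4\in\{0,1\}\quad\text{or}\quad(y_1,y_2)=h(y_3),
\]
and colour $0$ otherwise.

In a plane with $(y_3,y_4)$ fixed, the set of cells of colour $0$ is either empty or the complement of one cell. In the second case it is the union of six $1$-lines and four $2$-lines. As $n_1$ and $n_2$ are odd, Lemma \ref{share} applies with $p=2$.

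In a plane with $(y_1,y_2)$ fixed, the set of cells of colour $1$ is the union of two $3$-lines and either two or five $4$-lines. As $73\equiv13\equiv1\pmod3$, Lemma \ref{share} applies with $p=3$.

Every cell of colour $c$ has now been given to an $i$-line with $i\in I_c$, and we write the digit $i$ in it. The cells with digit $i$ on an $i$-line are exactly the cells given to that line, so (R2) holds. Only lines lying entirely in one colour class receive cells, so (R1) holds.
\end{proof}

This completes the proof of Theorem \ref{pair-exists}, and with it the proofs of Theorems \ref{main} and \ref{main-strong}.

\section{Open problems}

\subsection{Strong aperiodicity in the plane}

The theorem of \cite{DGGM2} that excludes $d=2$ from Theorem \ref{main-strong} concerns unions of axis-parallel rectangles.

\begin{question}
Does every bounded measurable translational tile of $\R^2$ have a tiling set with a non-zero period?
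\end{question}

\subsection{Connected and discrete tiles}

Our tiles straddle many parallel slabs, and they depend on irrational translations.

\begin{question}
Can the tile in Theorem \ref{main-strong} be chosen, for $d=3$, to have connected interior? Can it be chosen to have integer vertices?
\end{question}

\subsection{The size of the tile}

We have not tried to make the construction small. The sets $T_0$ and $T_1$ already have about $10^{12}$ points each.

\begin{question}
What is the least number of connected components of an aperiodic polygonal translational tile of $\R^2$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Bolzano} M. Balko, J. Greb\'ik, P. Hub\'a\v{c}ek, M. Kouteck\'y, M. Kripner, V. Rozho\v{n}, R. \v{S}\'amal, A. Z\'ame\v{c}n\'ik, \emph{Bolzano: case studies in LLM-assisted mathematical research}, arXiv:2604.16989.

\bibitem{Ber} R. Berger, \emph{The undecidability of the domino problem}, Mem. Amer. Math. Soc. \textbf{66} (1966).

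\bibitem{BH} S. Bhattacharya, \emph{Periodicity and decidability of tilings of $\Z^2$}, Amer. J. Math. \textbf{142} (2020), 255--266.

\bibitem{DGGM1} J. de Dios Pont, J. Greb\'ik, R. Greenfeld, J. Madrid, \emph{Periodicity and decidability of translational tilings by rational polygonal sets}, Expo. Math. (2024).

\bibitem{DGGM2} J. de Dios Pont, J. Greb\'ik, R. Greenfeld, J. Madrid, \emph{Translational tilings by axis-parallel polygonal sets}, arXiv:2610.15785.

\bibitem{DL} E. D. Demaine, S. Langerman, \emph{Tiling 3D space by (translates of) a single polycube is undecidable}, arXiv:2610.12392.

\bibitem{GBN} D. Girault-Beauquier, M. Nivat, \emph{Tiling the plane with one tile}, in: Topology and Category Theory in Computer Science, Oxford Univ. Press, 1991.

\bibitem{Gol} S. W. Golomb, \emph{Tiling with sets of polyominoes}, J. Combin. Theory \textbf{9} (1970), 60--71.

\bibitem{GT2} R. Greenfeld, T. Tao, \emph{Undecidable translational tilings with only two tiles, or one nonabelian tile}, Discrete Comput. Geom. \textbf{70} (2023), 1652--1706.

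\bibitem{GT} R. Greenfeld, T. Tao, \emph{A counterexample to the periodic tiling conjecture}, Ann. of Math. (2) \textbf{200} (2024), 301--363; arXiv:2211.15847.

\bibitem{GK} S. Grepstad, M. N. Kolountzakis, \emph{Bounded common fundamental domains for two lattices}, arXiv:2507.00604.

\bibitem{GS} B. Gr\"unbaum, G. C. Shephard, \emph{Tilings and Patterns}, W. H. Freeman, 1987.

\bibitem{Ken} R. Kenyon, \emph{Rigidity of planar tilings}, Invent. Math. \textbf{107} (1992), 637--651; erratum, \textbf{112} (1993), 223.

\bibitem{LW} J. C. Lagarias, Y. Wang, \emph{Tiling the line with translates of one tile}, Invent. Math. \textbf{124} (1996), 341--365.

\bibitem{OAI} OpenAI, \emph{A translational tile with no fully periodic tiling in dimension three}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Tsi} I. Tsiokos, \emph{A strongly aperiodic monotile in three dimensions}, arXiv:2609.19214.

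\end{thebibliography}

\end{document}
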